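\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\spinc}{\mathrm{Spin}^{c}}

\title{One-handles and the two orientations of a 4--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two homeomorphic, closed, simply connected smooth $4$--manifolds are
shown to differ by an idempotent operation: one cuts along an embedded
$3$--manifold and inserts the double of a ribbon homology cobordism.
Applying this to the two orientations of a symplectic manifold, we find
a $3$--manifold with no second homology that meets every homologically
essential PL sphere. We also obtain a simply connected $4$--manifold with
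large second homology in which no non-zero class is carried by a PL
sphere and the trefoil is not slice, although it is homeomorphic to one
in which every knot is slice.
\end{abstract}

\maketitle

\section{Introduction}

The Property P theorem of Kronheimer and Mrowka \cite{KM} belongs to the
circle of ideas around the Poincar\'e conjecture, which says that a
closed simply connected $3$--manifold can be built without $1$--handles.
The corresponding question in dimension four is Problem 4.18 of
\cite{Kirby}. We state its affirmative answer as a conjecture.

\begin{conj}\label{conj:handles}
Every closed, simply connected, smooth $4$--manifold has a handle
decomposition with no $1$--handles.
\end{conj}

By a \emph{PL sphere} in a smooth $4$--manifold we mean the union of the
cone on a knot, inside a smooth $4$--ball, with a smooth disk bounding
that knot outside the ball. We call it \emph{essential} if its homology
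class is non-zero. In a manifold without $1$--handles, each $2$--handle
determines a PL sphere, and these spheres generate $H_{2}$. So a closed
simply connected manifold with $b_{2}>0$ and no essential PL sphere would
disprove the conjecture.

We fall short of producing one, and Conjecture~\ref{conj:handles} remains
open. What we prove is that the obstruction is present once a
$3$--dimensional submanifold, or a contractible piece, has been removed.
The argument uses: (a) Taubes' non-vanishing theorem for symplectic
manifolds \cite{Taubes}; (b) Bauer's connected sum theorem \cite{Bauer};
(c) symplectic manifolds of signature zero \cite{Park}; (d) Wall's
$h$--cobordisms \cite{Wall}; and (e) the following description of how two
smooth structures differ. From now on, $4$--manifolds are smooth and
oriented, a bar denotes reversal of orientation, and $I=[0,1]$.

\begin{thm}\label{thm:local}
Let $X_{0}$ and $X_{1}$ be closed, simply connected $4$--manifolds with
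isomorphic intersection forms. Then there are a compact, connected,
orientable $3$--manifold $Y\subset X_{0}$, with $H^{2}(Y;\Z)=0$ and simply
connected complement, and a homology cobordism $W$ from $Y$ to itself,
which is a product along $\partial Y$, with the following properties.
\begin{enumerate}
\item The cobordism $W$ is the double of a homology cobordism that is
built on $Y$ with $2$--handles and $3$--handles only.
\item For every $m\ge 1$, replacing a product neighborhood $Y\times I$ by
the composite of $m$ copies of $W$ turns $X_{0}$ into $X_{1}$.
\end{enumerate}
\end{thm}

In particular, $X_{0}$ contains any number of disjoint, isotopic regions
such that modifying any non-empty collection of them gives $X_{1}$. We
apply the theorem to a manifold and its own mirror image.

\begin{thm}\label{thm:meets}
For every sufficiently large $n\equiv 3 \pmod 4$, there is a closed
$4$--manifold $Z$ homeomorphic to $\#^{n}(S^{2}\times S^{2})$ and a compact
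$3$--manifold $Y\subset Z$ such that $Z\setminus Y$ is simply connected,
$H_{2}(Z\setminus Y)\to H_{2}(Z)$ is surjective, and every essential PL
sphere in $Z$ meets $Y$.
\end{thm}

The same mechanism gives a companion statement. A knot is \emph{slice in}
$D$ if it bounds a smooth disk, in any homology class, in the complement
of an open ball in the interior of $D$.

\begin{thm}\label{thm:slice}
For $Z$ as above, there is a compact contractible $C\subset Z$ whose
exterior $D$ is simply connected and has the following properties.
\begin{enumerate}
\item There is no essential PL sphere in $D$. In particular, every handle
decomposition of $D$ has a $1$--handle.
\item The trefoil is not slice in $D$, but $D$ is homeomorphic to a smooth
manifold in which every knot is slice.
\end{enumerate}
\end{thm}

\medskip\noindent\textbf{Remarks.}
The closest earlier work is Yasui's \cite{Yasui}. He shows that a closed
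manifold without $1$--handles, with neither $b^{+}$ nor $b^{-}$ congruent
to $1$ mod $4$, cannot be symplectic in both orientations.
Proposition~\ref{prop:both} below is his argument, applied to a
submanifold. No closed simply connected manifold is known that would turn
his theorem into a counterexample. Our observation is that an
$h$--cobordism supplies a simply connected piece which embeds in a
symplectic manifold with either orientation. As in \cite{KM}, the
contradiction then comes from a closed manifold whose invariants must be
both zero and non-zero.

Casson showed that some contractible manifolds need $1$--handles (see
\cite[Problem 4.18]{Kirby}), using representations of the fundamental
group of the boundary. Simply connected manifolds with $b_{2}=1$ whose
generator is not carried by a PL sphere were found by Levine and Lidman
\cite{LL}. Whether slice knots can distinguish homeomorphic
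\emph{closed} manifolds is a question raised in \cite{MMP};
Theorem~\ref{thm:slice} does not answer it.

Theorem~\ref{thm:local} is a variant of the cork theorem
\cite{CFHS,Matveyev}, and starts from the same configuration of spheres,
which Ladu \cite{Ladu} studies under the name of a protocork. Disjoint
corks with prescribed individual effects are constructed in \cite{MS}.
The point here is that the protocork is a product $Y\times I$, so that it
has parallel copies. The description of the double of a ribbon cobordism
by surgery on circles comes from \cite{DLVW}.

\section{Stable cohomotopy invariants and spheres}

\subsection{The theorems of Taubes and Bauer}

Let $X$ be closed and simply connected, with $b^{+}(X)>1$. Bauer and
Furuta \cite{BF} attach to each $\spinc$ structure on $X$ a stable
cohomotopy class, which is a diffeomorphism invariant. We identify a
$\spinc$ structure with its first Chern class $c$, and call $c$
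\emph{stably basic} if the invariant is non-trivial. In that case the
Seiberg--Witten equations have a solution for every metric and
perturbation, so the usual a priori bounds show that there are only
finitely many stably basic classes.

\begin{thm}[Bauer \cite{Bauer}]\label{thm:Bauer}
\leavevmode
\begin{enumerate}
\item Let $X_{1}$ and $X_{2}$ be closed almost complex $4$--manifolds with
$b_{1}=0$ and $b^{+}\equiv 3\pmod 4$, whose canonical $\spinc$ structures
have odd Seiberg--Witten invariant. Then the sum of these $\spinc$
structures has non-trivial stable cohomotopy invariant on
$X_{1}\#X_{2}$.
\item If $c$ is stably basic on $X$, then $c+e$ is stably basic on
$X\#\CPbar$, where $e$ is the exceptional class.
\end{enumerate}
\end{thm}

By Taubes' theorem \cite{Taubes}, the canonical $\spinc$ structure of a
closed symplectic $4$--manifold with $b^{+}>1$ has Seiberg--Witten
invariant $\pm1$. Hence, if $Z$ is simply connected and symplectic with
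$b^{+}\equiv 3\pmod 4$, then $Z\#Z$ has a stably basic class.

\subsection{Spheres of square zero}

The next lemma is well known. The proof is that of Fintushel and Stern
\cite{FS} for the ordinary invariants.

\begin{lem}\label{lem:sphere}
If $X$ has a stably basic class, then it contains no smoothly embedded
sphere with square zero and non-zero homology class.
\end{lem}

\begin{proof}
Let $c$ be stably basic, and let $s$ be the class of such a sphere. We
identify homology and cohomology by Poincar\'e duality. For $k\ge1$, tube
$k$ parallel copies of the sphere to the exceptional sphere in
$X\#\CPbar$. The result is a smooth sphere of square $-1$ in the class
$ks+e$, so reflection in this class is induced by a diffeomorphism. The
reflection takes $c+e$ to
\[
   c+e+2\bigl(k\,(c\cdot s)-1\bigr)(ks+e).
\]
Since $s\ne0$, infinitely many of these classes are distinct. All are
stably basic, by Theorem~\ref{thm:Bauer}, and this is impossible.
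\end{proof}

\subsection{Submanifolds that embed with both orientations}

\begin{prop}\label{prop:both}
Let $Z$ be closed, simply connected and symplectic, with
$b^{+}\equiv3\pmod 4$. Let $E\subset Z$ be a codimension-zero submanifold
that also admits an orientation-reversing embedding $j\colon E\to Z$.
Then every PL sphere in the interior of $E$ is null-homologous in $Z$.
\end{prop}

\begin{proof}
Let the sphere be the union of a cone in a ball $B\subset E$ and a smooth
disk $\Delta$ outside $B$. Let $\alpha$ be its class in $H_{2}(E)$. Remove
the interior of $B$ from one copy of $Z$ and the interior of $j(B)$ from
another, and identify the two boundaries by $j$. Because $j$ reverses
orientation, the result is the oriented connected sum $Z\#Z$.

The disks $\Delta$ and $j(\Delta)$ join to form a smooth sphere, with
class $(\alpha,-j_{*}\alpha)$ in $H_{2}(Z)\oplus H_{2}(Z)$. Its square is
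$\alpha\cdot\alpha-\alpha\cdot\alpha=0$. Since $Z\#Z$ has a stably basic
class, Lemma~\ref{lem:sphere} shows that the class of this sphere is
zero. In particular, $\alpha$ is zero in $H_{2}(Z)$.
\end{proof}

\section{Proofs of the theorems}

\subsection{The middle level}

Let $X_{0}$ and $X_{1}$ be as in Theorem~\ref{thm:local}. They are
$h$--cobordant by \cite{Wall}. The standard handle moves give the
$h$--cobordism a decomposition with $k$ two-handles, $k$ three-handles and
no others, whose boundary map is the identity matrix. We may assume that
$k\ge1$.

In the middle level $M$ we then have two families of disjoint spheres with
trivial normal bundle, $A=A_{1}\cup\dots\cup A_{k}$ and
$B=B_{1}\cup\dots\cup B_{k}$. They meet transversely, with
$A_{i}\cdot B_{j}=\delta_{ij}$. Surgery on $A$ turns $M$ into $X_{0}$, and
surgery on $B$ turns it into $X_{1}$. Let $N$ be a regular neighborhood of
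$A\cup B$, and let $E$ be its exterior. Thus
\[
   X_{0}=E\cup N_{A},\qquad X_{1}=E\cup N_{B},
\]
where $N_{A}$ and $N_{B}$ are obtained from $N$ by the two surgeries.

The following lemma is due to Casson.

\begin{lem}\label{lem:Casson}
After an isotopy of $B$, we can arrange that $A\cup B$ is connected and
$E$ is simply connected.
\end{lem}

\begin{proof}
The complement of $A$ in $M$ is the complement of a union of circles in
$X_{0}$, so it is simply connected. The same holds for $B$. The finitely
generated group $\pi_{1}(E)$ is therefore generated by finitely many
conjugates of meridians of $A$, and also by finitely many conjugates of
meridians of $B$.

A finger move of $B$ through $A$ changes $\pi_{1}(E)$ by adding one
relation, making a chosen conjugate of the first kind commute with a
chosen conjugate of the second. After finitely many such moves,
$\pi_{1}(E)$ is abelian. The spheres form a basis of a unimodular
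sublattice of $H_{2}(M)$, so $H_{1}(E)=0$. Further finger moves make
$A\cup B$ connected, and they keep the group trivial.
\end{proof}

Next we choose an equator on each $A_{i}$ passing through all the points
of $A_{i}\cap B$. These points can be put in any cyclic order. Since
$A_{i}\cdot B_{j}=\delta_{ij}$, we can require the following.
\begin{itemize}
\item[($*$)] Along the equator of $A_{i}$ there is first a positive point
of $A_{i}\cap B_{i}$. The remaining points follow in consecutive pairs,
and the two points of each pair lie on the same $B_{j}$ and have opposite
signs.
\end{itemize}

\begin{lem}\label{lem:product}
The manifold $N_{A}$ is a product $Y\times I$, where $Y$ is a compact,
connected, orientable $3$--manifold with $H^{2}(Y;\Z)=0$.
\end{lem}

\begin{proof}
Write a tubular neighborhood of $A_{i}$ as $S^{2}\times D^{2}$, so that
$B$ meets it in fibers $\{p\}\times D^{2}$. Let $P_{j}$ be the planar
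surface obtained from $B_{j}$ by removing these disks. Surgery replaces
$S^{2}\times D^{2}$ by $B^{3}\times S^{1}$. So $N_{A}$ is the union of $k$
copies of $B^{3}\times S^{1}$ and the pieces $P_{j}\times D^{2}$.

The boundary circle of $P_{j}$ corresponding to $p$ is attached by a map
\[
   S^{1}\times D^{2}\to \partial B^{3}\times S^{1},\qquad
   (\theta,w)\mapsto\bigl(g_{p}(w),\theta^{\pm1}\bigr),
\]
where $g_{p}$ parametrizes a small disk around $p$. The map $g_{p}$ can be
taken independent of $\theta$ because the trivialization of the normal
bundle of $B_{j}$ extends over $\{p\}\times D^{2}$. Up to isotopy, $g_{p}$
is determined by whether it preserves orientation.

Identify $B^{3}$ with $D^{2}\times I$, with the chosen equator as
$\partial D^{2}\times\{\frac12\}$. Take the disk around $p$ to be
$\epsilon_{p}\times I$, for a small arc $\epsilon_{p}\subset\partial D^{2}$.
Identify the normal fiber of $P_{j}$ with $I\times I$. We can then take
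$g_{p}(u,v)=(h_{p}(u),v)$, where $h_{p}$ parametrizes $\epsilon_{p}$ in
whichever direction the orientation requires. All the attaching maps now
preserve the last coordinate. Hence $N_{A}=Y\times I$, where
\[
   Y=\bigcup_{i=1}^{k}(D^{2}\times S^{1})_{i}\;\cup\;
     \bigcup_{j=1}^{k}(P_{j}\times I).
\]

This manifold is orientable because $N_{A}$ is, and connected because
$A\cup B$ is. Let $a_{i}$ be the core of the $i$th solid torus. Then $Y$
is homotopy equivalent to a $2$--complex consisting of a graph that
contains the circles $a_{i}$, together with one $2$--cell for each $P_{j}$.
The boundary of the $j$th cell is the cycle
$\sum_{i}(A_{i}\cdot B_{j})\,a_{i}=a_{j}$. The cellular boundary map is
therefore split injective, and $H^{2}(Y;\Z)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

We take $Y$ to be $Y\times\{\frac12\}\subset N_{A}\subset X_{0}$. Its
complement is homotopy equivalent to $E$, so it is simply connected. We
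set $W=N_{B}$.

We recover $N$ from $Y\times I$ by surgery on the circles
$a_{i}\times\{\frac12\}$, with the product framing. Surgery on a circle in
a level set amounts to inserting a $2$--handle followed by its mirror
image. So $N$ is the double of the cobordism from $Y$ obtained by
attaching $2$--handles along the $a_{i}$. Its middle level $Y'$ is
obtained from $Y$ by replacing each $D^{2}\times S^{1}$ with
$\partial D^{2}\times D^{2}$.

The sphere $B_{j}$ is the union of $P_{j}$ and the disks
$\{p\}\times D^{2}$, so it lies in $Y'$. Surgery on it amounts to
inserting a $3$--handle followed by its mirror image. Thus
\[
   W=R\cup_{H}\bar R,
\]
where $R$ is built on $Y$ by attaching $2$--handles along the $a_{i}$ and
$3$--handles along the $B_{j}$, and $H$ is the outgoing end of $R$. The
boundary map from the $3$--handles to the $2$--handles is the identity
matrix, so $R$ is a homology cobordism. In particular $H$ is connected.
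This proves the first assertion.

Let $X^{(m)}$ be the union of $E$ and the composite of $m$ copies of $W$.
We have $X^{(1)}=X_{1}$. Suppose inductively that $X^{(m)}$ is
diffeomorphic to $X_{1}$. Since
\[
   W\cup_{Y}W=R\cup_{H}(\bar R\cup_{Y}R)\cup_{H}\bar R,
\]
we obtain $X^{(m+1)}$ from $X^{(m)}$ by replacing a collar $H\times I$
with $\bar R\cup_{Y}R$.

The cobordism $\bar R$ is built on $H$ with $k$ one-handles, whose belt
spheres are the $B_{j}\subset Y'$, and $k$ two-handles, attached along the
cores $\gamma_{i}=\partial D^{2}\times\{0\}$ of the new solid tori in
$Y'$. Inserting a $1$--handle and its mirror image forms a connected sum
with $S^{1}\times S^{3}$. Inserting a $2$--handle and its mirror image
performs surgery on the attaching circle. So $X^{(m+1)}$ is obtained from
\[
   V=X^{(m)}\mathbin{\#}\bigl(\#^{k}(S^{1}\times S^{3})\bigr)
\]
by surgery on $\gamma_{1},\dots,\gamma_{k}$.

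Because $X^{(m)}$ is simply connected, $\pi_{1}(V)$ is free on generators
$t_{1},\dots,t_{k}$ dual to the non-separating $3$--spheres. These
$3$--spheres meet $Y'$ in the $B_{j}$. The word represented by
$\gamma_{i}$ can therefore be read off from its successive intersections
with the $B_{j}$, which are the points of $A_{i}\cap B$ in their cyclic
order on the equator. By ($*$), this word reduces to $t_{i}$.

Homotopic links in a $4$--manifold are isotopic, so we may take each
$\gamma_{i}$ to be $S^{1}\times\{\mathrm{pt}\}$ in the $i$th summand.
Surgery on this circle turns $S^{1}\times S^{3}$ into $S^{4}$ for either
framing, since both framings extend over the exterior
$S^{1}\times B^{3}$. Hence $X^{(m+1)}$ is diffeomorphic to $X^{(m)}$. \qed

\subsection{Proof of Theorem~\ref{thm:meets}}

By \cite{Park}, for every sufficiently large odd $n$ there is a closed
symplectic manifold $Z$ homeomorphic to $\#^{n}(S^{2}\times S^{2})$. We
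take $n\equiv3\pmod4$. The intersection forms of $Z$ and $\bar Z$ are
isomorphic, so we can apply Theorem~\ref{thm:local} with $X_{0}=Z$ and
$X_{1}=\bar Z$.

This gives $Y\subset Z$ with simply connected complement. The exterior $E$
of $Y$ embeds in $\bar Z$, which is to say that it has an
orientation-reversing embedding in $Z$. By excision and duality,
\[
   H_{2}(Z,E)\cong H^{2}(Y;\Z)=0,
\]
so $H_{2}(E)\to H_{2}(Z)$ is surjective. A PL sphere that misses $Y$ can
be moved by an ambient isotopy into the interior of $E$. It is then
null-homologous in $Z$, by Proposition~\ref{prop:both}. \qed

\subsection{Proof of Theorem~\ref{thm:slice}}

The cork theorem \cite{CFHS,Matveyev} says that an $h$--cobordism between
closed simply connected $4$--manifolds is a product outside a compact
contractible sub-cobordism. The product part can be taken simply connected
\cite{KirbyCorks}. We apply this to an $h$--cobordism from $Z$ to
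$\bar Z$. We obtain a compact contractible $C\subset Z$ whose exterior $D$
is simply connected and also embeds in $\bar Z$.

The boundary of $D$ is a homology sphere, and $H_{2}(D)\to H_{2}(Z)$ is an
isomorphism. By Proposition~\ref{prop:both}, there is no essential PL
sphere in $D$. Since $H_{2}(D)\ne0$, every handle decomposition of $D$ has
a $1$--handle.

Suppose that a knot $K$ is slice in $D$. The slice disk and the cone on
$K$ form a PL sphere, so the disk is null-homologous. The zero class is
characteristic in the spin manifold $Z$, and $Z$ has signature zero.
Robertello's theorem \cite{Robertello} then shows that the Arf invariant
of $K$ vanishes. So $K$ is not the trefoil.

Finally, let
\[
   D'=\bar C\mathbin{\#}\bigl(\#^{n}(S^{2}\times S^{2})\bigr).
\]
The manifolds $D$ and $D'$ are simply connected, with the same oriented
homology sphere as boundary and the same even intersection form. They are
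therefore homeomorphic \cite{Freedman,Boyer}. Every knot is slice in
$S^{2}\times S^{2}$ \cite{Norman}, and hence in $D'$. \qed

\end{document}
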